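# Brauer's k(B)-conjecture for abelian defect groups and primes p ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $k(B)\le |D|$ for every $p$-block $B$ of a finite group with abelian defect group $D$, provided $p\ge5$. There is no restriction on the rank or shape of $D$, on the inertial quotient, or on the group. The proof uses the classification of finite simple groups.

## 1. Introduction

Brauer conjectured that the number $k(B)$ of irreducible characters in a $p$-block $B$ with defect group $D$ is at most $|D|$. This holds for $p$-solvable groups, by Nagao's reduction and the $k(GV)$ theorem [Nag, GMRS]. For arbitrary groups and abelian $D$, the best previous results known to me are the following.

- Brauer proved the conjecture for $D$ of rank at most 2 [Fe, VII.10.13].
- Sambale [Sa17] proved it when $D$ has no elementary abelian direct summand of order $p^3$, improved to $p^4$ in the published version. Ardito and Sambale [AS] reached rank 5 for $p=3$.
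- Sambale [Sa14] proved $k(B)\le|D|^{3/2}$ in general.
- Malle [Ma18] showed that blocks of quasisimple groups are not minimal counterexamples. No reduction of the conjecture to quasisimple groups was available.
- For $p=2$ the conjecture follows from Ruhstorfer's proof of the Alperin–McKay conjecture [Ru25], together with [KM13] and the $k(GV)$ theorem. For odd $p$ the Alperin–McKay conjecture is, to my knowledge, open even for abelian $D$.

We remove all restrictions on the abelian group $D$ when $p\geq5$.

> **Theorem.** Let $p\ge5$, and let $B$ be a $p$-block of a finite group with abelian defect group $D$. Then $k(B)\le|D|$.

Thus the conjecture holds for abelian defect groups at every prime other than 3. The prime 3 is not treated here.

The main point is that an upper bound does not require knowledge of the Clifford-theoretic cocycles that enter the inductive Alperin–McKay condition. It suffices to embed the characters of a block equivariantly into those of an affine group in which all such cocycles vanish. We do this for reductive groups with connected centre in §4. In §6 we reduce to these groups by exchanging diagonal automorphisms for multiplication by linear characters, a form of the usual duality for crossed products.

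Throughout, $p\ge5$ and $\mathcal O$ is the ring of a sufficiently large $p$-modular system. We use standard block theory [Fe, Nav] and the following two theorems.

**(HZ)** All irreducible characters in a block with abelian defect groups have height zero [KM13].

**(GV)** If $H$ is $p$-solvable and $O_{p'}(H)=1$, then $k(H)\le|H|_p$ [Nag, GMRS]. In particular, $k(Q\rtimes E)\le|Q|$ for a $p$-group $Q$ and a $p'$-group $E\le\operatorname{Aut}(Q)$.

Consequently, a block of a twisted group algebra of a $p$-solvable group $H$ has at most $|H|_p$ irreducible characters. Indeed, Fong's reductions replace $H$ by a section $H_1$ with $O_{p'}(H_1)=1$, and a twisted group algebra of $H_1$ has at most $k(H_1)$ irreducible characters.

## 2. Counting

For a finite group $A$ acting on a finite set $\Omega$, put
$$k(A,\Omega)=\sum_{\omega\in\Omega/A}k(A_\omega)=\frac1{|A|}\sum_{xy=yx}|\Omega^{\langle x,y\rangle}|.$$
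If $N\trianglelefteq X$ and $\Omega\subseteq\operatorname{Irr}(N)$ is $X$-stable, the theorems of Clifford and Gallagher give
$$|\operatorname{Irr}(X\mid\Omega)|\le k(X/N,\Omega).\tag{1}$$
Equality holds if every member of $\Omega$ extends to its stabiliser. If an $A$-map $\Omega'\to\Omega$ has fibres of size at most $m$, then
$$k(A,\Omega')\le m\,k(A,\Omega).\tag{2}$$

For $N\le A$ and $g,h\in A$ we have
$$\sum_{x\in gN,\ y\in hN,\ xy=yx}|\Omega^{\langle x,y\rangle}|\le|N|\,k(N,\Omega).\tag{3}$$
To see this, fix $\omega\in\Omega$. The elements of $gN$ fixing $\omega$ form a coset of $U=N_\omega$ or the empty set, and likewise for $hN$. An element $x$ commutes with either $0$ or $|C_U(x)|$ elements of a coset of $U$. Applying this twice shows that two cosets contain at most $|U|k(U)$ commuting pairs. Summing over $\omega$ gives (3).

Now let $A_i$ act on $\Omega_i$, let $H\le A_1\times A_2$, and put $N=H\cap A_2$. Grouping commuting pairs by their images in $H/N\le A_1$ and using (3) gives a version of Nagao's inequality:
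$$k(H,\Omega_1\times\Omega_2)\le k(H/N,\Omega_1)\,k(N,\Omega_2).\tag{4}$$

We also need the following standard fact.

**(T)** Let $U=U_1\times\dots\times U_n\trianglelefteq\Gamma$, where $\Gamma$ permutes the factors, and let $\eta=\prod\eta_j\in\operatorname{Irr}(U)$. Suppose that each $\eta_j$, inflated to $U$, extends to its stabiliser in $N_\Gamma(U_j)$. Then $\eta$ extends to $\Gamma_\eta$.

For the proof, tensor-induce one extension for each $\Gamma_\eta$-orbit of factors and multiply the results.

**Definition.** The pair $(A,\Omega)$ is *$m$-bounded* if $k(H,\Omega^n)\le m^n$ for all $n\geq1$ and all $p'$-subgroups $H\le A\wr S_n$.

A *model of order $m$* for $(A,\Omega)$ consists of an abelian $p$-group $Q$ of order $m>1$, groups $W\trianglelefteq E\le\operatorname{Aut}(Q)$ with $p\nmid|W|$, and an isomorphism $A\cong E/W$, such that:

- **(M1)** there is an $A$-equivariant injection $\Omega\to\operatorname{Irr}(Q\rtimes W)$;
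- **(M2)** every irreducible character of $Q\rtimes W$ extends to its stabiliser in $Q\rtimes E$.

A model restricts to a model for every subgroup of $A$.

**Lemma 1.** *A pair with a model of order $m$ is $m$-bounded.*

*Proof.* Let $H\le A\wr S_n$ be a $p'$-group. Its preimage $\hat H\le E\wr S_n$ is a $p'$-group acting faithfully on $Q^n$. By (M1), (M2), (T), (1) and (GV),
$$k(H,\Omega^n)\le k\bigl(H,\operatorname{Irr}(Q^n\rtimes W^n)\bigr)=k(Q^n\rtimes\hat H)\le m^n.\qquad∎$$

**Lemma 2.** *Suppose that $|A|=2$, $m\ge4p$, $|\Omega|\le m$ and $k(A,\Omega)\le m$. Then $(A,\Omega)$ is $m$-bounded.*

*Proof.* Let $H\le A\wr S_n$ be a $p'$-group, $K=H\cap A^n$ and $T=H/K\le S_n$. Fix commuting $s,t\in T$. Suppose that $\langle s,t\rangle$ has $o=o(s,t)$ orbits on $\{1,\dots,n\}$, of which $f$ are fixed points. Let $K_0$ consist of the elements of $K$ supported on these fixed points. Then
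$$|K:K_0|\le2^{n-f}\le4^{n-o}\le(m/p)^{n-o}.$$

Repeated use of (4) gives $k(K_0,\Omega^f)\le m^f$. Any two lifts of $s,t$ have at most $m^{o-f}$ common fixed points on the other factor $\Omega^{n-f}$. Apply (3) to each pair of $K_0$-cosets above $(s,t)$. The commuting lifts of $(s,t)$ then contribute at most
$$|K:K_0|^2\,|K_0|\,m^o\le|K|\,(m/p)^n\,p^o$$
to $|H|\,k(H,\Omega^n)$. Hence, by (GV),
$$k(H,\Omega^n)\le\frac{(m/p)^n}{|T|}\sum_{st=ts}p^{o(s,t)}=(m/p)^n\,k(C_p\wr T)\le m^n.\qquad∎$$

## 3. Clifford theory

Let $M\trianglelefteq X$, and let $b$ be an $X$-stable block of $M$ with abelian defect group $Q$. Let $X[b]\trianglelefteq X$ consist of the elements that induce inner automorphisms of the algebra $\mathcal OMb$.

Choose a maximal $b$-Brauer pair $(Q,f)$, with canonical character $\lambda$. Put $C=C_M(Q)$ and $W=N_M(Q,f)/C$, a $p'$-group. Let $C_X(Q,f)$ be the stabiliser of $f$ in $C_X(Q)$. For $x\in C_X(Q,f)$, extend $\lambda$ to a character $\tilde\lambda$ of $C\langle x\rangle$. For $w\in W$ write $\tilde\lambda^w=\varepsilon_w\tilde\lambda$ with $\varepsilon_w\in\operatorname{Irr}(C\langle x\rangle/C)$. Then $\omega_x(w)=\varepsilon_w(x)$ defines a linear character of $W$.

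**(D1)** By Dade's theory ([Da, Cor. 12.6], [Mu, Thm 3.13]),
$$X[b]=M\cdot\{x\in C_X(Q,f):\omega_x=1\}.$$
In particular, $X[b]$ contains all $p$-elements of $C_X(Q,f)$. Moreover, if $X[b]=M$, then exactly one block of $X$ covers $b$.

**(D2)** Suppose that $X=M\langle x\rangle$ for a $p'$-element $x\in C_X(Q,f)$. Then the blocks of $X$ covering $b$ have defect group $Q$ and inertial quotient $\ker\omega_x$. This holds because the canonical characters of the blocks of $C\langle x\rangle$ covering $f$ are the extensions of $\lambda$.

**Lemma 3.** *Let $B$ be a block of $X$ with abelian defect group $D$, covering the $X$-stable block $b$ of $M$. Suppose that $X/M$ is $p$-solvable and $p\nmid|X:MD|$. Then there is a $p'$-subgroup $A\le X/X[b]$ with*
$$k(B)\le|D:D\cap M|\;k(A,\operatorname{Irr}(b)).$$

*Proof.* The group $Q=D\cap M$ is a defect group of $b$. Since $\operatorname{Br}_D(b)\ne0$, the group $D$ fixes one of the block idempotents $f$ occurring in $\operatorname{Br}_Q(b)$. By (D1), $D\le Y:=X[b]$, so $X/Y$ is a $p'$-group.

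Let $c$ be a block of $Y$ covered by $B$, and put $A=X_c/Y$. By (1), $k(B)\le k(A,\operatorname{Irr}(c))$. As $Y$ fixes every character of $b$, restriction defines an $A$-map $\operatorname{Irr}(c)\to\operatorname{Irr}(b)$. By (2), it suffices to bound its fibres by $|Y/M|_p=|D:Q|$.

Let $R=Z(\mathcal OMb)$, and let $\mathcal C$ be the centraliser of $\mathcal OMb$ in $\mathcal OYb$. By the definition of $Y$, the algebra $\mathcal C$ is a twisted group algebra of $Y/M$ over $R$, and $\mathcal OYb=\mathcal OMb\otimes_R\mathcal C$. In particular, $c$ is a block idempotent of $\mathcal C$.

For $\theta\in\operatorname{Irr}(b)$, specialise along the central character $R\to\mathcal O$ of $\theta$. This gives a twisted group algebra $\mathcal C_\theta$ of $Y/M$ over $\mathcal O$. The members of $\operatorname{Irr}(c\mid\theta)$ correspond to the irreducible characters of $\mathcal C_\theta c$. The ring $R$ is commutative, complete and local, so central idempotents lift from $\mathcal C/J(R)\mathcal C$ to $\mathcal C$. Hence $\mathcal C_\theta c$ is a single block. By (GV) it has at most $|Y/M|_p$ irreducible characters. ∎

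## 4. Reductive groups with connected centre

Let $\mathbf S$ be a simple, simply connected algebraic group in characteristic $r\ne p$. Let $F$ be a standard, possibly twisted, Frobenius map defining an $\mathbb F_q$-structure, and let $\mathbf T_0$ be the standard maximal torus. Put $\tilde{\mathbf S}=\mathbf S$ if $Z(\mathbf S)=1$, and $\tilde{\mathbf S}=(\mathbf S\times\mathbf T_0)/Z(\mathbf S)$ otherwise.

In this section $\mathbf G$ is an $F$-stable Levi subgroup of $\tilde{\mathbf S}$. Both $\mathbf G$ and its dual $\mathbf G^*$ have connected centre. We write $G=\mathbf G^F$, and similarly for other groups. Let $e$ be the order of $q$ modulo $p$.

An *admissible automorphism* $\gamma=(\sigma,\nu)$ of $\mathcal OG$ is one of the form $g\mapsto\nu(g)\sigma(g)$. Here $\sigma$ is a bijective endomorphism of $\mathbf G$ commuting with $F$, and $\nu$ is a linear character of $G/[\mathbf G,\mathbf G]^F$ of $p'$-order. It acts on characters by $\chi^\gamma=\nu\cdot(\chi\circ\sigma)$.

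For a sufficiently large finite group $\mu$ of $p'$-roots of unity, $\gamma$ is a group automorphism of $\mu\times G$. We identify blocks of $G$ with the blocks of $\mu\times G$ over the inclusion $\mu\to\mathcal O^\times$. In this way §3 applies to admissible automorphisms.

**Proposition 4.** *Let $b$ be a block of $G$ with abelian defect groups. Let $Z\le Z(\mathbf G)^F$ be a $p$-subgroup that is a direct factor of $G$. Suppose that the block $\bar b$ of $G/Z$ dominated by $b$ has defect $d>0$. Let $\mathcal A$ be the group of admissible automorphisms fixing $b$ and $Z$, and let $A$ be its image in the outer automorphism group of the block algebra of $\bar b$. Then $(A,\operatorname{Irr}(\bar b))$ has a model of order $p^d$.*

### Results used

**(L1) Jordan decomposition** ([DM, Thm 7.1], [CS, Thm 3.1]). The irreducible characters $\chi_{y,\psi}$ of $G$ are labelled by the $G^*$-classes of pairs $(y,\psi)$, with $y\in G^*$ semisimple and $\psi$ a unipotent character of $C_{G^*}(y)$. The labelling preserves multiplicities in Deligne–Lusztig characters, up to the usual sign. It satisfies:

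- $\hat z\chi_{y,\psi}=\chi_{zy,\psi}$ for $z\in Z(\mathbf G^*)^F$;
- $\chi_{y,\psi}\circ\sigma=\chi_{\sigma^*(y),\,\psi\circ\sigma^{*-1}}$ for $\sigma^*$ dual to $\sigma$;
- $R_{\mathbf M}^{\mathbf G}\chi^M_{y,\psi}=\pm\chi_{y,\psi}$ if $C_{\mathbf G^*}(y)$ lies in the $F$-stable Levi subgroup $\mathbf M^*$.

**(L2) Unipotent characters** ([BMM, Thm 3.2], [CS, Thm 3.4]). The unipotent characters of a connected reductive group $\mathbf C$ are partitioned into series $\mathcal E(C,(\mathbf L,\kappa))$, indexed by the $C$-classes of unipotent $e$-cuspidal pairs. The group $N_C(\mathbf L,\kappa)/L$ acts as a reflection group on the cocharacter lattice of the Sylow $\Phi_e$-torus of $Z^\circ(\mathbf L)$, viewed over $\mathbb Z[\zeta_e]$. Its irreducible characters are in bijection with the series. The bijection can be chosen equivariant under the bijective endomorphisms that commute with $F$ and fix $(\mathbf L,\kappa)$.

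Moreover, suppose that a bijective endomorphism commuting with $F$ acts on an $F$-stable maximal torus as $\pm r^a$ times a Weyl group element. Then it fixes all unipotent characters [GM, Thm 4.5.11].

For the next two statements, let $s\in G^*$ be a semisimple $p'$-element and $\mathbf C=C_{\mathbf G^*}(s)$. If $\mathbf G$ has type $E_8$, assume that $s$ is isolated. Let $(\mathbf L,\kappa)$ be a unipotent $e$-cuspidal pair of $\mathbf C$. Let $\mathbf K^*$ be the centraliser in $\mathbf G^*$ of the product of the Sylow $\Phi_{ep^i}$-tori ($i\ge0$) of $Z^\circ(\mathbf L)$, so that $\mathbf K^*\cap\mathbf C=\mathbf L$. Let $\mathbf K\le\mathbf G$ be a dual Levi subgroup, and put
$$\lambda=\chi^K_{s,\kappa},\qquad Q=Z(\mathbf K)^F_p.$$

**(L3) Blocks.** Let $b$ be a block meeting the Lusztig series $\mathcal E(G,s)$. Then $(\mathbf L,\kappa)$ can be chosen so that:

- $\lambda$ has central defect, $\mathbf K=C^\circ_{\mathbf G}(Q)$ and $K=C_G(Q)$;
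- $(Q,f)$ is a $b$-Brauer pair, where $f$ is the block of $\lambda$;
- $R_{\mathbf K}^{\mathbf G}\lambda\in\mathbb Z\operatorname{Irr}(b)$.

For good $p$ see [CE99, Thms 2.5 and 4.1], [CE04, Prop. 13.19] and [KM23, §§2–3]. For $E_8$ at $p=5$ see [En], [KM13, §6] and [KM23].

**(L4) Constituents.** If $\mathbf G$ is not of type $E_8$, then for every pair $(\mathbf L,\kappa)$ the constituents of $R_{\mathbf K}^{\mathbf G}\lambda$ have the form $\chi_{s,\psi}$ with $\psi\in\mathcal E(C,(\mathbf L,\kappa))$. This is the parametrisation of blocks in [CE99] combined with the case $t=1$ of [KM23, Thm 1].

In type $E_8$, with $s$ isolated, $R_{\mathbf K}^{\mathbf G}\lambda$ has at most $k(N_G(\mathbf K,\lambda)/K)$ distinct constituents ([BMM], [KM13, Thm 1.4], [KM23], [Ho]).

These results are usually stated for the $e$-split Levi subgroup above $\mathbf K$ obtained by using only $i=0$. The two forms agree by the last property in (L1).

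Lusztig induction is independent of the parabolic subgroup for $q>2$ [BM]. For $q=2$, choose the parabolic so that $R_{\mathbf K}^{\mathbf G}$ factors through that $e$-split Levi subgroup. The only other transitivity we need is $R_{\mathbf K}^{\mathbf G}=\pm R_{\mathbf M}^{\mathbf G}R_{\mathbf K}^{\mathbf M}$ on $\mathcal E(K,y)$ when $C_{\mathbf G^*}(y)\le\mathbf M^*$. It holds by [BDR, Thm 1.3], using the intersection of the parabolic with $\mathbf M$.

**(L5) Morita equivalence** ([BR], [BDR, §7]). If $s$ is a semisimple $p'$-element with $C_{\mathbf G^*}(s)\le\mathbf M^*$, Deligne–Lusztig cohomology gives a Morita equivalence between the sums of blocks of $M$ and of $G$ associated with $s$. It preserves defect groups up to isomorphism. Its bimodule is independent, up to isomorphism, of the parabolic subgroup.

### Proof of Proposition 4

Let $b$ meet $\mathcal E(G,s)$, where $s$ is a semisimple $p'$-element.

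**Step 0. Non-isolated blocks of $E_8$.** Suppose that $\mathbf G$ has type $E_8$ and $s$ is not isolated. Then $Z=1$, and $\nu=1$ for all admissible automorphisms. The proper Levi subgroup $\mathbf M^*=C_{\mathbf G^*}(Z^\circ(\mathbf C))$ contains $\mathbf C$ and is determined by $s$. So each $\gamma\in\mathcal A$, after multiplication by an inner automorphism, stabilises $\mathbf M$ and $\mathcal E(M,s)$.

Twisting the bimodule of (L5) by $\gamma$ only changes the parabolic subgroup, so it gives an isomorphic bimodule. (This observation is used in [Ru22b].) Let $c$ be the block of $M$ corresponding to $b$. It follows that $\gamma$ fixes $c$ and that $\operatorname{Irr}(c)\to\operatorname{Irr}(b)$ is equivariant. Also, $\gamma$ is inner on $\mathcal OGb$ exactly when it is inner on $\mathcal OMc$. Hence the proposition for $\mathbf M$ implies it for $b$.

From now on we may therefore use (L3) and (L4).

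**Step 1. Local structure.** Choose $(\mathbf L,\kappa)$ as in (L3). Since $b$ has abelian defect groups, $f$ has the same defect as $b$. Thus $(Q,f)$ is a maximal pair, and $W=N_G(Q,f)/K$ is a $p'$-group. The character $\lambda$ is trivial on $Q$, so it is the canonical character of $f$.

Put $V=Z(\mathbf K^*)^F_p=Z^\circ(\mathbf L)^F_p$, a group of order $|Q|$. The characters $\hat t\lambda$ for $t\in V$ lie in $f$ and in distinct Lusztig series. Only $\lambda$ is trivial on $Q$. Hence
$$\operatorname{Irr}(f)=\{\hat t\lambda:t\in V\},$$
and $t\mapsto\hat t|_Q$ identifies $V$ with $\operatorname{Irr}(Q)$.

Let $\mathcal N$ be the stabiliser of $(Q,f)$ in $\mathcal A$. Then $\mathcal A=\operatorname{Inn}(G)\mathcal N$, and $\mathcal N$ fixes $(\mathbf K,\lambda)$. Let $E$ be the group it induces on $\bar Q=Q/Z$. The block $\bar b$ has defect group $\bar Q$ and inertial quotient $W\trianglelefteq E$. We show that $(\bar Q,W,E)$ is a model.

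**Step 2. Labels.** Let $\mathbf T^*$ be a maximally split torus of $\mathbf L$, and let $(\mathbf T,\theta)$ be a pair in $\mathbf K$ dual to $(\mathbf T^*,s)$. Its $K$-class is determined by $\lambda$. So any $\gamma=(\sigma,\hat z)\in\mathcal N$ can be adjusted by $K$ to fix $(\mathbf T,\theta)$.

The dual endomorphism $\sigma^*$ can then be chosen to stabilise $\mathbf T^*$ and $\mathbf K^*$, with $z\sigma^*(s)=s$. It therefore stabilises $\mathbf C$ and $\mathbf L$. By (L1) for $\mathbf K$, it fixes $\kappa$. Its action on $V$ is the action of $\gamma$ on $\operatorname{Irr}(Q)$.

Conversely, an element of $N_C(\mathbf L,\kappa)$ normalises $\mathbf K^*$ and can be adjusted by $L$ to normalise $\mathbf T^*$. The dual Weyl group element then fixes $(\mathbf K,\lambda)$. So duality identifies $W$ with $N_C(\mathbf L,\kappa)/L$, compatibly with the actions on $V$.

For $t\in V$ put $\mathbf C_t=C_{\mathbf G^*}(st)$ and
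$$\mathcal L_t=\{\chi_{st,\psi}:\psi\in\mathcal E(C_t,(\mathbf L,\kappa))\},\qquad\mathcal L=\bigcup_{t\in V}\mathcal L_t.$$
The relative Weyl group of $(\mathbf L,\kappa)$ in $C_t$ is the stabiliser $W_t$.

Two labels $(t,\psi)$ and $(t',\psi')$ give the same character exactly when they are $W$-conjugate. Indeed, a conjugating element of $G^*$ fixes $s$, and by (L2) it can be adjusted by $C_{t'}$ to fix $(\mathbf L,\kappa)$. By (L1),
$$(\chi_{st,\psi})^\gamma=\chi_{s\sigma^*(t),\,\psi\circ\sigma^{*-1}}.$$

For one $t$ in each $\mathcal N$-orbit on $V$, choose the equivariant bijection $\operatorname{Irr}(W_t)\to\mathcal E(C_t,(\mathbf L,\kappa))$ of (L2), and transport it along the orbit. This gives an isomorphism of $\mathcal N$-sets
$$\mathcal L\cong\{(t,\eta):t\in V,\ \eta\in\operatorname{Irr}(W_t)\}/W\cong\operatorname{Irr}(Q\rtimes W).\tag{5}$$
The characters in $\mathcal L_t$ lie over $\hat t|_Z$. So those trivial on $Z$ correspond to $\operatorname{Irr}(\bar Q\rtimes W)$.

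**Step 3. An $\mathcal N$-equivariant injection $\operatorname{Irr}(\bar b)\to\operatorname{Irr}(\bar Q\rtimes W)$.** Let $d^1$ denote multiplication by the characteristic function of the $p$-regular elements. Let $\chi\in\operatorname{Irr}(b)$, which has height zero by (HZ). Brauer's congruences [Nav, Ch. 3] give an integer $c_\chi$ prime to $p$ such that
$$|Q|\,\langle\chi,d^1\xi\rangle\equiv c_\chi\,\frac{\xi(1)}{|G:Q|_p}\pmod p\qquad\text{for all }\xi\in\mathbb Z\operatorname{Irr}(b).$$
The degree of $\xi=R_{\mathbf K}^{\mathbf G}\lambda$ has $p$-part $|G:Q|_p$, so $\langle\chi,d^1\xi\rangle\ne0$. Now $d^1$ commutes with Lusztig induction, and $|Q|\,d^1\lambda=\sum_{t\in V}\hat t\lambda$. Thus $\chi$ is a constituent of $R_{\mathbf K}^{\mathbf G}(\hat t\lambda)$ for some $t\in V$.

We have $\chi\in\mathcal L_t$ in each of the following two situations.

(a) *All components of $\mathbf L$ have type $A$.* Then $\kappa$ and $\hat t\lambda$ are uniform functions. The assertion follows because Jordan decomposition preserves Deligne–Lusztig multiplicities.

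(b) *$\mathbf M^*=C_{\mathbf G^*}(t)$ is a Levi subgroup not of type $E_8$.* It contains $\mathbf K^*$ and $\mathbf C_t=C_{\mathbf M^*}(s)$, and
$$R_{\mathbf K}^{\mathbf G}(\hat t\lambda)=\pm R_{\mathbf M}^{\mathbf G}\bigl(\hat t\,R_{\mathbf K}^{\mathbf M}\lambda\bigr).$$
Apply (L4) to $\mathbf M$, and then (L1).

The centraliser of a $p$-element is a Levi subgroup, except for centralisers of type $A_4A_4$ in $E_8$ when $p=5$. That exception falls under (a). So the only remaining case is that $\mathbf G$ has type $E_8$, $t=1$, and $\mathbf L$ has a component not of type $A$.

In this case the isolated element $s$ has order $1,2,3,4$ or $6$, because order $5$ gives $\mathbf C$ of type $A_4A_4$. Each $\sigma^*$ acts on $\mathbf T^*$ as $r^a$ times a Weyl group element. We have $s^{r^a}=s^{\pm1}$, and $-1$ lies in the Weyl group of $E_8$. So $\sigma^*$ acts as $\pm r^aw$ with $w$ fixing $s$, that is, with $w$ in the Weyl group of $\mathbf C$.

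By (L1) and (L2), $\mathcal N$ therefore acts trivially on $\mathcal E(G,s)$. By (L4),
$$|\operatorname{Irr}(b)\cap\mathcal E(G,s)|\le k(W)=|\mathcal L_1|.$$
Any injection of the first set into $\mathcal L_1$ is equivariant.

In all cases, (5) now gives the required injection.

**Step 4. Extendibility.** Let $t\in V$ be trivial on $Z$, and let $\eta\in\operatorname{Irr}(W_t)$. To prove (M2) it suffices to extend $\eta$ to $E_{t,\eta}$. Indeed, the product of $\hat t$ with such an extension, induced from $\bar Q\rtimes E_{t,\eta}$ to $\bar Q\rtimes WE_{t,\eta}$, extends the character labelled by $(t,\eta)$.

Write $W_t=\prod_jW_j$ according to the $F$-simple factors $\mathbf C_{t,j}$ of $[\mathbf C_t,\mathbf C_t]$, omitting trivial $W_j$. The group $E_t$ permutes the $W_j$. Put $V_j=[V,W_j]\le\mathbf T^*\cap\mathbf C_{t,j}$. This is a group of characters of $\bar Q$. The group $W_j$ acts faithfully on it, by coprimality, and the other factors act trivially.

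Let $E_j$ be the group induced on $V_j$ by $N_{E_t}(W_j)$, and let $P_j$ be its central subgroup of power maps. We claim that $E_j/W_jP_j$ is a section of $S_3$.

Fix a simple factor $\mathbf J$ of $\mathbf C_{t,j}$. If $\sigma^*$ stabilises $\mathbf C_{t,j}$, compose it with a power of $F$ so that it stabilises $\mathbf J$. This does not change its action on $V$. Since $\sigma^*$ commutes with $F$, its action on $V_j$ is determined by its action on $\mathbf T^*\cap\mathbf J$. Modulo powers of $r$ and the Weyl group of $\mathbf J$, the possible actions form a subgroup of $S_3$. This includes the exceptional isogenies in types $B_2$, $G_2$ and $F_4$.

Suppose that the image of $\sigma^*$ in $S_3$ is trivial. Then it acts on $\mathbf T^*\cap\mathbf C_{t,j}$ as $r^aw$, where $w$ is an $F$-fixed Weyl group element. Both $\sigma^*$ and an endomorphism acting as $r^a$ fix the $j$-th component of $(\mathbf L,\kappa)$, the latter by (L2). So $w$ induces an element of $W_j$, and $\sigma^*$ induces an element of $W_jP_j$. This proves the claim.

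Each $\eta_j\in\operatorname{Irr}(W_j)$ extends to the central product $W_jP_j$. As $P_j$ is central in $E_j$, the extension is invariant under $(E_j)_{\eta_j}$. It extends further to $(E_j)_{\eta_j}$, since the quotient has cyclic Sylow subgroups. Now (T) shows that $\eta$ extends to $E_{t,\eta}$.

**Step 5. $W$ is generated by elements $w$ with $[Q,w]$ cyclic.** By (L2), $W$ is generated by reflections, each belonging to one $F$-simple factor of $\mathbf C$. Let $w$ be such a reflection. We have $[Q,w]\cong[V,w]$. Since $w$ is a $p'$-element, $[V,w]$ can be computed in that factor and does not depend on its isogeny type. Undoing restriction of scalars, and changing $q$ and $e$ accordingly, we may assume that $\mathbf C$ is simple.

Write $F=q\phi$ on the cocharacters of $\mathbf T^*$, with $\phi$ of finite order. As $p\ge5$, the $p$-part of $\phi$ lies in the Weyl group. It centralises the Sylow $\Phi_e$-torus of $Z^\circ(\mathbf L)$, whose centraliser is $\mathbf L$. So it centralises $Z^\circ(\mathbf L)$.

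Hence $Z^\circ(\mathbf L)$ has no $\Phi_{ep^i}$-part with $i>0$. Thus $V$ is the reduction of the reflection lattice in (L2) modulo a power of a prime of degree one above $p$. It follows that $[V,w]$ is cyclic.

**Step 6. $A\cong E/W$.** By (D1), it suffices to show that $\omega_\gamma=1$ for every $p'$-element $\gamma\in\mathcal N$ centralising $\bar Q$. Here $\omega_\gamma$ is formed for $\bar b$. Let $w$ be a generator as in Step 5, and put
$$\mathbf H=C_{\mathbf G}\bigl((Z(\mathbf K)^w)^\circ\bigr).$$
This is an $F$-stable Levi subgroup containing $\mathbf K$ and the representatives of $w$. It is $\gamma$-stable because $\gamma$ centralises $W$. Since $w$ is a $p'$-element, $C_Q(w)$ lies in $(Z(\mathbf K)^w)^\circ$, and hence is central in $\mathbf H$.

Let $c$ be the block of $H$ having $(Q,f)$ as a Brauer pair. The pair is maximal, with inertial quotient $W_H\le W$ containing $w$. Apply Step 3 to $c$; this is possible because either $\mathbf H=\mathbf G$ or $\mathbf H$ is not of type $E_8$. It shows that $\gamma$ fixes every irreducible character of the dominated block $\bar c$ of $H/Z$. So $\gamma$ also fixes every irreducible Brauer character of $\bar c$.

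Let $c'$ be a block of $(\mu\times H/Z)\rtimes\langle\gamma\rangle$ covering $\bar c$. The last statement gives $l(c')\ge l(\bar c)$. Both blocks have cyclic defect groups modulo the central $p$-subgroup $C_Q(w)/Z$. So for both, the number of Brauer characters equals the inertial index. By (D2),
$$|W_H\cap\ker\omega_\gamma|=l(c')\ge l(\bar c)=|W_H|.$$
Hence $\omega_\gamma(w)=1$. As these elements $w$ generate $W$, we get $\omega_\gamma=1$.

Steps 3, 4 and 6 provide the model. ∎

## 5. Sporadic groups and exceptional covers

Call a quasisimple group $L$ *special* if one of the following holds:

- $L/Z(L)$ is sporadic or the Tits group;
- $L/Z(L)$ is one of $B_3(2)$, $B_3(3)$, $D_4(2)$, $G_2(3)$, $G_2(4)$, $F_4(2)$, ${}^2E_6(2)$, and $L$ is not a quotient of the corresponding group $\mathbf S^F$.

**Proposition 5.** *Let $b$ be a block of a special group $L$, with abelian defect group $Q$ of order $p^d>1$. Consider the automorphisms of $L$ that fix $b$ and centralise $Z(L)$, and let $A$ be their image in $\operatorname{Out}(\mathcal OLb)$. Then $(A,\operatorname{Irr}(b))$ is $p^d$-bounded.*

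*Proof.* The outer automorphisms of $L$ centralising $Z(L)$ form a group of order at most $2$. When its order is $2$, a corresponding extension $L.2$ exists [At]. For $D_4(2)$ and ${}^2E_6(2)$ the bound uses that $S_3$ acts faithfully on the exceptional multiplier $2^2$.

The blocks of $L$ and $L.2$ with abelian defect groups satisfy Brauer's inequality. In the sporadic case they are isotypic to their Brauer correspondents [Sa15]. These are Morita equivalent to twisted group algebras of $p$-solvable groups, so (GV) applies. In the other cases $|L|_p\le p^2$, and Brauer's rank 2 theorem applies.

If $A=1$, we get a model with $W=E=1$. So let $|A|=2$. By (D1), a unique block $b'$ of $L.2$ covers $b$. Thus $k(A,\operatorname{Irr}(b))=k(b')\le p^d$. If $d\ge2$, Lemma 2 applies.

Let $d=1$, and let $a$ be the inertial index of $b$. If no element of $L.2\setminus L$ centralises $Q$ and fixes a maximal $b$-pair $(Q,f)$, then $b'$ has inertial index $a'=2a$. Otherwise $a'=a/2$, by (D1) and (D2). Let $u$ be the number of $A$-fixed characters of $b$. Then
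$$k(b)=a+\frac{p-1}a,\qquad\frac{k(b)+3u}2=k(b')=a'+\frac{p-1}{a'}.$$
This gives $u=a$ in the first case and $u=(p-1)/a$ in the second. In both cases $2u$ divides $p-1$, and $k(b)=u+(p-1)/u$. So $C_u\trianglelefteq C_{2u}\le\operatorname{Aut}(C_p)$ is a model, and Lemma 1 applies. ∎

## 6. Proof of the theorem

We use the step of Späth's reduction that deals with components ([Sp, §7], [NS, Thm 6.1]).

**(S)** Let $K\trianglelefteq G$ be perfect, with $Z(K)\le Z(G)$ and $K/Z(K)\cong S^n$, where the simple group $S$ satisfies the inductive Alperin–McKay condition at $p$. Let $D_0$ be a noncentral defect group of a block of $K$. Then there is an $N_G(D_0)$-stable subgroup $N_K(D_0)\le K_0<K$. There is also an $N_G(D_0)$-equivariant bijection $\theta\mapsto\theta'$ between the height zero characters of $K$ and of $K_0$ lying in blocks with defect group $D_0$. With $H=K_0N_G(D_0)$, there are bijections $\operatorname{Irr}(G\mid\theta)\to\operatorname{Irr}(H\mid\theta')$. All these bijections are compatible with block induction.

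For $p\ge5$ the inductive condition holds for alternating groups and groups of Lie type in characteristic $p$ [Sp], for Suzuki and Ree groups [Ma14], and for linear and unitary groups [Ru22a, §12].

Choose a counterexample $(G,B)$ to the theorem, first with $|D|$ minimal and then with $|G:O_{p'}(Z(G))|$ minimal.

**Step 1. Standard reductions.** By the Fong–Reynolds theorem, every block of a normal subgroup covered by $B$ is $G$-stable.

Suppose that such a block of $K\trianglelefteq G$ has defect zero. Fong's second reduction, in its form for blocks of defect zero, replaces $G$ by a central $p'$-extension of $G/KO_{p'}(Z(G))$, preserving $D$ and $k(B)$. So $K$ is central. In particular, $O_{p'}(G)\le Z(G)$.

We also have:
$$\text{if }C_G(D)\le K\trianglelefteq G,\text{ then }p\nmid|G:K|.\tag{6}$$
Indeed, $B$ is then the only block covering the stable block of $K$ below it. So $DK/K=1$ is a Sylow $p$-subgroup of $G/K$ [Nav, Ch. 9].

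**Step 2. $O_p(G)=1$.** Suppose that $P=O_p(G)\ne1$, and put $C=C_G(P)$. Since $P\le D$, (6) shows that $G/C$ is a $p'$-group. Let $c$ be the block of $C$ covered by $B$. It has defect group $D$. Let $I$ be its inertial quotient.

We have $P\le C_D(I)$ and $D=C_D(I)\times[D,I]$. So every $\tau\in\operatorname{Irr}(P)$ extends to an $I$-invariant linear character of $D$. The Broué–Puig $*$-construction [BP] with this extension permutes $\operatorname{Irr}(c)$ and multiplies central characters on $P$ by $\tau$.

Hence all fibres of $\operatorname{Irr}(c)\to\operatorname{Irr}(P)$ have the same size. The fibre over $1$ is the set of characters of the block of $C/P$ dominated by $c$. By minimality it has at most $|D:P|$ elements. Now (1), (2) and (GV) give the contradiction
$$k(B)\le|D:P|\;k(P\rtimes G/C)\le|D|.$$

**Step 3. The components.** By Steps 1 and 2, $Z(G)$ is a $p'$-group and $F^*(G)=Z(G)N$, where $N=L_1\cdots L_n$ is the product of the components. Step 1, applied to the normal closure of $L_i$, gives $D\cap L_i\ne1$ for every $i$.

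It follows that $C_G(D)\le G_0:=\bigcap_iN_G(L_i)$. By (6), $G/G_0$ is a $p'$-group. By Schreier's conjecture, $G_0/N$ is solvable. So $G/N$ is $p$-solvable.

If $K_1/K_2$ is a chief factor of $G$ of $p$-power order, stability of the covered blocks gives $K_1=(D\cap K_1)K_2$. Consequently
$$p\nmid|G:ND|.\tag{7}$$

Suppose that some $L_i/Z(L_i)$ satisfies the inductive Alperin–McKay condition. Apply (S) to the normal closure $K$ of $L_i$ and to $D_0=D\cap K$. By (HZ) and the Harris–Knörr correspondence, the proper subgroup $H\ge Z(G)$ has a block $B'$ with $k(B')=k(B)$ and defect group conjugate to $D$. This contradicts minimality.

By the classification of finite simple groups and their Schur multipliers, each $L_i$ is therefore special or a quotient of a quasisimple group $\mathbf S_i^F$ as in §4, with $\mathbf S_i$ not of type $A$.

**Step 4. Passing to connected centres.** If $L_i$ is special, put $\hat L_i=\tilde L_i=L_i$. Otherwise put
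$$\hat L_i=\mathbf S_i^F,\qquad Z_i=Z(\tilde{\mathbf S}_i)^F_p,\qquad\tilde L_i=\tilde{\mathbf S}_i^F/Z_i.$$
Since $|Z(\mathbf S_i)|\le4<p$, the group $Z_i$ is a direct factor of $\tilde{\mathbf S}_i^F$. Also $\hat L_i\trianglelefteq\tilde L_i$, with abelian quotient of $p'$-order.

In the second case, $\operatorname{Aut}(\hat L_i)=\operatorname{Aut}(L_i/Z(L_i))$ is the semidirect product of $\tilde{\mathbf S}_i^F/Z(\tilde{\mathbf S}_i^F)$ with the group of field and graph automorphisms [GLS, §2.5]. The latter act diagonally on $\mathbf S_i\times\mathbf T_0$. So $\operatorname{Aut}(\hat L_i)$ acts on $\tilde{\mathbf S}_i^F$ by admissible automorphisms, and hence on $\tilde L_i$.

Thus $G$ acts on $\prod\tilde L_i$. The kernel $Y$ of $\prod\hat L_i\to N$ is a $G$-invariant central $p'$-subgroup. Put $\tilde N=(\prod\tilde L_i)/Y$. Then $N\trianglelefteq\tilde N$, and the subgroup $N$ of $G$ acts on $\tilde N$ by conjugation. We can therefore form
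$$\tilde G=(\tilde N\rtimes G)/\{(x^{-1},x):x\in N\}.$$
In this group $\tilde G=\tilde NG$ and $\tilde N\cap G=N$.

Let $\Lambda=\operatorname{Irr}(\tilde N/N)$, and let $\mu$ be a finite group of $p'$-roots of unity containing the values of all its members. View $\mu\times\Lambda$ as the group of functions $y\mapsto z\nu(y)$ on the coset space $\tilde G/G=\tilde N/N$. This group of functions is stable under $\tilde G$. Put
$$G^\sharp=(\mu\times\Lambda)\rtimes\tilde G.$$

Evaluation at the trivial coset is a linear character of the normal $p'$-subgroup $\mu\times\Lambda$. Since $\Lambda$ separates points, its inertia group is $(\mu\times\Lambda)\rtimes G$. It extends to a linear character of this group that is trivial on $G$. By the Fong–Reynolds theorem, $B$ corresponds to a block $B^\sharp$ of $G^\sharp$ with defect group $D$ and $k(B^\sharp)=k(B)$.

The subgroup $M=\mu\times\tilde N$ is normal in $G^\sharp$, because $\nu\in\Lambda$ acts on it by $(z,y)\mapsto(z\nu(y)^{\pm1},y)$. The quotient $G^\sharp/M\cong\Lambda\rtimes(G/N)$ is $p$-solvable. By (7), $p\nmid|G^\sharp:MD|$.

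**Step 5. Conclusion.** Let $b$ be a block of $M$ covered by $B^\sharp$, and let $X$ be its stabiliser in $G^\sharp$. Choose $b$ so that the Fong–Reynolds correspondent of $B^\sharp$ in $X$ has defect group $D$. Lemma 3 gives a $p'$-subgroup $A\le X/X[b]$ with
$$k(B)\le|D:D\cap M|\;k(A,\operatorname{Irr}(b)).\tag{8}$$

The block $b$ lies over the inclusion $\mu\to\mathcal O^\times$, and $Y$ is a $p'$-group. Hence
$$\mathcal OMb\cong\bigotimes_i\mathcal O\tilde L_ib_i$$
for blocks $b_i$ of $\tilde L_i$. These have abelian defect groups, of orders $p^{d_i}>1$, and $\prod p^{d_i}=|D\cap M|$.

The group $X$ permutes the tensor factors. Let $A_i$ be the image in $\operatorname{Out}(\mathcal O\tilde L_ib_i)$ of the stabiliser of the $i$-th factor. If $L_i$ is special, this stabiliser acts by automorphisms of $L_i$ that centralise $Z(L_i)\le Z(G)$. Otherwise it acts by admissible automorphisms. By Proposition 5, or by Proposition 4 and Lemma 1, the pair $(A_i,\operatorname{Irr}(b_i))$ is $p^{d_i}$-bounded.

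Let $J$ be a set of representatives for the $X$-orbits on the factors, and let $n_j$ be the length of the orbit of $j$. We obtain a homomorphism
$$X\longrightarrow\prod_{j\in J}A_j\wr S_{n_j},$$
compatible with the action on $\operatorname{Irr}(b)=\prod_{j\in J}\operatorname{Irr}(b_j)^{n_j}$.

Its kernel is $X[b]$. Clearly the kernel acts by inner automorphisms. Conversely, an element of $X[b]$ acts trivially on the centre of the tensor product, so it stabilises every factor, as $k(b_i)>1$. It is inner on each factor by the Krull–Schmidt theorem, applied to the tensor product as a bimodule over that factor.

Thus $A$ is a $p'$-subgroup of $\prod_jA_j\wr S_{n_j}$. Boundedness and repeated use of (4) give
$$k(A,\operatorname{Irr}(b))\le\prod_{j\in J}p^{d_jn_j}=|D\cap M|.$$
By (8), $k(B)\le|D|$. This contradiction proves the theorem. ∎

## References

- [AS] C. G. Ardito, B. Sambale, *Cartan matrices and Brauer's k(B)-Conjecture V*, arXiv:1911.10710.
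- [At] J. H. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.
- [BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, *Derived categories and Deligne–Lusztig varieties II*, Ann. of Math. 185 (2017).
- [BM] C. Bonnafé, J. Michel, *Computational proof of the Mackey formula for q > 2*, J. Algebra 327 (2011).
- [BMM] M. Broué, G. Malle, J. Michel, *Generic blocks of finite reductive groups*, Astérisque 212 (1993).
- [BP] M. Broué, L. Puig, *Characters and local structure in G-algebras*, J. Algebra 63 (1980).
- [BR] C. Bonnafé, R. Rouquier, *Catégories dérivées et variétés de Deligne–Lusztig*, Publ. Math. IHÉS 97 (2003).
- [CE99] M. Cabanes, M. Enguehard, *On blocks of finite reductive groups and twisted induction*, Adv. Math. 145 (1999).
- [CE04] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.
- [CS] M. Cabanes, B. Späth, *Equivariance and extendibility in finite reductive groups with connected center*, Math. Z. 275 (2013).
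- [Da] E. C. Dade, *Block extensions*, Illinois J. Math. 17 (1973).
- [DM] F. Digne, J. Michel, *On Lusztig's parametrization of characters of finite groups of Lie type*, Astérisque 181–182 (1990).
- [En] M. Enguehard, *Sur les l-blocs unipotents des groupes réductifs finis quand l est mauvais*, J. Algebra 230 (2000).
- [Fe] W. Feit, *The Representation Theory of Finite Groups*, North-Holland, 1982.
- [GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.
- [GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.
- [GMRS] D. Gluck, K. Magaard, U. Riese, P. Schmid, *The solution of the k(GV)-problem*, J. Algebra 279 (2004).
- [Ho] R. Hollenbach, *On e-cuspidal pairs of finite exceptional groups of Lie type*, J. Pure Appl. Algebra 226 (2022).
- [KM13] R. Kessar, G. Malle, *Quasi-isolated blocks and Brauer's height zero conjecture*, Ann. of Math. 178 (2013).
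- [KM23] R. Kessar, G. Malle, *Jordan correspondence and block distribution of characters*, arXiv:2311.13510.
- [Ma14] G. Malle, *On the inductive Alperin–McKay and Alperin weight conjecture for groups with abelian Sylow subgroups*, J. Algebra 397 (2014).
- [Ma18] G. Malle, *On a minimal counterexample to Brauer's k(B)-conjecture*, Israel J. Math. 228 (2018).
- [Mu] M. Murai, *On blocks of normal subgroups of finite groups*, Osaka J. Math. 50 (2013).
- [Nag] H. Nagao, *On a conjecture of Brauer for p-solvable groups*, J. Math. Osaka City Univ. 13 (1962).
- [Nav] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge, 1998.
- [NS] G. Navarro, B. Späth, *On Brauer's height zero conjecture*, J. Eur. Math. Soc. 16 (2014).
- [Ru22a] L. Ruhstorfer, *Quasi-isolated blocks and the Alperin–McKay conjecture*, Forum Math. Sigma 10 (2022).
- [Ru22b] L. Ruhstorfer, *Jordan decomposition for the Alperin–McKay conjecture*, Adv. Math. 394 (2022).
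- [Ru25] L. Ruhstorfer, *The Alperin–McKay and Brauer's height zero conjecture for the prime 2*, Ann. of Math. 201 (2025).
- [Sa14] B. Sambale, *On the Brauer–Feit bound for abelian defect groups*, Math. Z. 276 (2014).
- [Sa15] B. Sambale, *Broué's isotypy conjecture for the sporadic groups and their covers and automorphism groups*, Internat. J. Algebra Comput. 25 (2015).
- [Sa17] B. Sambale, *Cartan matrices and Brauer's k(B)-Conjecture IV*, J. Math. Soc. Japan 69 (2017); arXiv:1412.7020.
- [Sp] B. Späth, *A reduction theorem for the Alperin–McKay conjecture*, J. reine angew. Math. 680 (2013).
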